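# Uniqueness of special Lagrangian tangent cones with singular links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a multiplicity one tangent cone to a special Lagrangian current is unique whenever its singularities away from the vertex are modelled on stable cones. This extends Simon's theorem to singular links. Neither integrability nor exactness is assumed, and the cone need not be a cylinder. For integrable cones we allow conical stratifications of any depth. For rigid tangent cones to exact special Lagrangians we prove uniqueness, with a polynomial rate, under no assumption on the singular set.

## 1. Introduction

The dilations of a minimal submanifold about one of its points subconverge to cones, and a central question of regularity theory is whether the limit is independent of the subsequence. Suppose one tangent cone has multiplicity one and a smooth link. Then uniqueness was proved by Allard–Almgren [AA] under an integrability hypothesis, and by Simon [S1] in general, using a Łojasiewicz inequality for the area of the link.

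Much less is known when the link is singular. Most results concern cylinders $\mathbb R^k\times\mathbf K$, where $\mathbf K$ has a smooth link; for hypersurfaces see Simon [S2], Székelyhidi [Sz] and Firester–Tsiamis–Wang [FTW]. Székelyhidi points out the difficulty of proving a Łojasiewicz–Simon inequality on a singular link, and uses an explicit obstruction in its place.

For exact special Lagrangians, Collins–Li [CL] proved uniqueness of $\mathbb R^k\times\mathbf K$ when $\mathbf K$ is integrable with connected link. Ye [Y] described the nearby singular set when $\mathbf K$ is stable, and Li–Székelyhidi [LS] treated related tangent flows. Li [L] recently proved uniqueness for integrable cones in $\mathbb C^3$ whose links have transverse double points, under a condition on the intersection pattern. Integrability can fail, even for Harvey–Lawson cones [ChL]. In this paper we treat cones with singular links that need be neither cylindrical nor integrable.

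By a *special Lagrangian* we mean a locally integral $n$-current without boundary in an open subset of $\mathbb C^n$, $n\ge3$, calibrated by $\operatorname{Re}\Omega$, where $\Omega=dz_1\wedge\dots\wedge dz_n$ [HL]. It is *exact* if the Liouville form $\lambda=\frac12\omega(x,dx)$ is exact on its regular part.

A *harmonic function* on a special Lagrangian cone is a function that is harmonic on the regular part and bounded on bounded sets. Examples are the linear functions and the Hamiltonians $\mu_A=\frac12\omega(x,Ax)$, $A\in\mathfrak{su}(n)$. A multiplicity one cone with connected regular part is *rigid* if every homogeneous harmonic function of degree $2$ is some $\mu_A$.

Following Joyce [J], a non-planar cone $\mathbf K\subset\mathbb C^m$, $m\ge3$, with smooth connected link is *stable* if it is rigid and its only homogeneous harmonic functions with degree in $(0,2)$ are linear. The basic example is the Harvey–Lawson cone
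$$\mathbf K_{HL}=\{z\in\mathbb C^3:\ |z_1|=|z_2|=|z_3|,\ z_1z_2z_3\ge0\}.$$
Others were found by Ohnita [O]. We say that a cone $\mathbf C$ has *stable singularities* if at each singular point $p\neq0$ some tangent cone of $\mathbf C$ is a rotation of a multiplicity one cylinder $\mathbb R^k\times\mathbf K$ with $\mathbf K$ stable.

**Theorem 1.1.** *Let $N$ be a special Lagrangian, and let $\mathbf C$ be a multiplicity one tangent cone of $N$ at $0$ with stable singularities. Then $\mathbf C$ is the only tangent cone of $N$ at $0$. Moreover, for some $C,\kappa>0$ and all small $r$,*
$$\mathbf d(r^{-1}N,\mathbf C)\le C|\log r|^{-\kappa}.\tag{1.1}$$

The distance $\mathbf d$ is defined in Section 1.1, and it controls a power of the Hausdorff distance. Logarithmic rates occur already for smooth links [ChL]. The hypothesis of Theorem 1.1 is local on the link, and nothing is assumed about the Jacobi fields of $\mathbf C$ itself.

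**Corollary 1.2.** *If $\mathbf K_1,\mathbf K_2$ are stable, then $\mathbf K_1\times\mathbf K_2$ is unique whenever it occurs as a multiplicity one tangent cone of a special Lagrangian.*

For instance, $\mathbf K_{HL}\times\mathbf K_{HL}\subset\mathbb C^6$ is singular along two curved three-dimensional cones. It is not rigid, because $\operatorname{Re}(z_1z_4)$ is harmonic on it.

We deduce Theorem 1.1 from a result that allows unstable singularities and strata of any depth. Informally, $\mathbf C$ is *conically stratified* if it looks like an irreducible cone at all small scales around all its singular points (Definition 2.3). A *Kuranishi family* is a Lyapunov–Schmidt reduction of the special Lagrangian equation by bi-Lipschitz deformations of $\mathbf C$ (Definition 2.4). Rigid cones have one, as do cones that are integrable through such deformations.

**Theorem 1.3.** *Let $N$ be a special Lagrangian, and let $\mathbf C$ be a tangent cone of $N$ at $0$ which is conically stratified and has a Kuranishi family. Then $\mathbf C$ is the only tangent cone of $N$ at $0$, and (1.1) holds.*

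The uniqueness theorem of [CL] is a special case (Example 2.5). For examples with deeper singularities, let $m=3l$ and put
$$\mathbf C_l=\Big\{\Big(e^{it}z,\ ie^{-imt}\frac{|z|}{\sqrt m}\Big):\ z\in(\mathbf K_{HL})^l,\ t\in\mathbb R\Big\}\subset\mathbb C^{3l+1}.$$
The link of $\mathbf C_l$ has $l-1$ nested singular strata, with transverse cones $(\mathbf K_{HL})^j$ for $1\le j<l$.

**Corollary 1.4.** *If $3\nmid l$, then $\mathbf C_l$ is unique whenever it occurs as a multiplicity one tangent cone of a special Lagrangian.*

In the exact, rigid case the singularities can be completely arbitrary.

**Theorem 1.5.** *Let $N$ be an exact special Lagrangian with a rigid tangent cone $\mathbf C$ at $0$. Then $\mathbf C$ is the only tangent cone of $N$ at $0$, and $\mathbf d(r^{-1}N,\mathbf C)\le Cr^\alpha$ for some $C,\alpha>0$ and all small $r$.*

**Remark 1.6.** In Theorem 1.5 the link may have self-intersections, branch points, or points where its own tangent cones are not known to be unique. The general uniqueness problem remains open. We do not treat higher multiplicity, or degree two harmonic functions that change the singularities of the link. In particular our results do not contain [L].

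We now describe the proofs. On an exact special Lagrangian, a primitive $\beta$ of $\lambda$ is harmonic and measures the speed at which the dilations move. Its use in uniqueness problems goes back to [CL] and [LS]. For Theorem 1.5 we never compare $N$ with $\mathbf C$ quantitatively. Instead, the balancing of torques shows that a blow-up limit of $\beta$ is orthogonal to every $\mu_A$. On a rigid cone the limit therefore has no degree two part, and a three annulus lemma follows.

For Theorem 1.3 we bound the $L^2$ distance from $N$ to a member of the Kuranishi family by $\|x^\perp\|_{L^2}$. As in [S2, Sz, CL], the issue is concentration near the singular set. If concentration occurs, an averaging argument selects a point and a scale where the blow-up decays at infinity. Although $N$ need not be exact, this blow-up is exact, because $\lambda$ is small on $N$ and moving the origin changes $\lambda$ by an exact form. A Liouville theorem then gives a contradiction. The argument needs no induction over strata.

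For Theorem 1.1 it remains to construct an analytic Kuranishi family. The singular strata must be allowed to bend, and the transverse cones to rotate along them. Related deformation problems are studied in [J, R, MP]. We show that stability makes solutions of the Poisson equation on $\mathbf C$ extend to ambient $C^{2,\alpha}$ Hamiltonians. We then solve the nonlinear equation inside an analytic Banach manifold of $C^{1,\alpha}$ symplectic maps.

Section 2 contains preliminaries and examples. Section 3 proves the non-concentration estimate. Theorems 1.5 and 1.3 are proved in Section 4, and Theorem 1.1 in Section 5.

### 1.1. Notation

- We write $R=|x|$ and $\omega(u,v)=\langle Ju,v\rangle$. Ambient derivatives are denoted by $D$, and tangential ones by $\nabla$. On a Lagrangian, $\lambda$ is dual to $\frac12Jx^\perp$.
- Integrals over $N$ are taken against its mass measure $\|N\|$. Its regular part is $N_{reg}$.
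- $\mathbf C$ is a multiplicity one special Lagrangian cone with link $\Sigma$. Its space of homogeneous harmonic functions of degree $2$ is $\mathfrak H$.
- $\mathcal A=\{1\le R\le2\}$ and $\mathcal A^*=\{\frac12\le R\le4\}$.
- For currents of finite mass in $B_8$ we set
$$\mathbf d(N,N')=\sup\Big\{\int_N\phi-\int_{N'}\phi:\ \phi\in C^1_c(B_8),\ |D\phi|\le1\Big\},$$
$$\delta(N)^2=\int_{N\cap B_8}|x^\perp|^2,\qquad E(N)=8^{-n}\|N\|(B_8)-\lim_{s\to0}s^{-n}\|N\|(B_s).$$

## 2. Basic Results

### 2.1. Compactness and monotonicity

We use the following standard facts [S3]. Special Lagrangians with locally bounded mass subconverge as currents, as varifolds, and locally in the Hausdorff sense. In $B_8$ this convergence is detected by $\mathbf d$. By Allard's theorem it is smooth near multiplicity one regular points of the limit. The lower density bound shows that the Hausdorff distance in $B_4$ is at most $C\mathbf d^{1/(n+1)}$.

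Put $N_j=2^jN$, $\delta_j=\delta(N_j)$ and $E_j=E(N_j)$. The monotonicity formula gives $E_j\downarrow0$ and
$$\delta_j^2\le C\sum_{k\ge j}2^{j-k}(E_k-E_{k+1})\le CE_j.\tag{2.1}$$
Stationarity gives $\frac d{dt}\int_{e^tN}\phi=\int_{e^tN}x^\perp\cdot D\phi$. Hence, with $C$ depending on a mass bound,
$$\mathbf d(N,sN)\le C\delta(N)\qquad\text{for }1\le s\le2.\tag{2.2}$$

### 2.2. Harmonic functions on singular special Lagrangians

The singular set of an area-minimizing integral $n$-current is countably $(n-2)$-rectifiable [DMS, KW]. So on any compact set there are Lipschitz cutoffs $0\le\chi_j\le1$ that vanish near the singular set, tend to $1$ almost everywhere, and satisfy $\int_N|\nabla\chi_j|^2\to0$. To construct them, use logarithmic cutoffs around countably many compact pieces of $C^1$ submanifolds, and ordinary cutoffs on balls covering the remaining $\mathcal H^{n-2}$-null set. Choose their energies with small sum, and pass to a finite subcover.

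In particular, bounded harmonic functions on $N_{reg}$ have locally finite energy. Call $u\in C^2(N_{reg})$ *admissible* if $\nabla u\in L^1_{loc}(\|N\|)$ and there are cutoffs as above with $\int|\nabla\chi_j||\nabla u|\to0$. Functions of locally finite energy are admissible. This includes a primitive $\beta$ of $\lambda$, which is harmonic [CL, Lemma 2.12].

**Lemma 2.1.** *Let $u$ be admissible on a special Lagrangian $N$ in $B_1$.*

*(i) For $s<1$ there are $\epsilon,C>0$, depending only on $n$ and $s$, such that*
$$\|N\|(\{|u|>M\})\le\epsilon\quad\Longrightarrow\quad\int_{N\cap B_s}(|u|-M)_+\le C\int_N|\nabla u|.$$

*(ii) If $|\Delta u|\le K$, then $u$ is locally bounded. For $x_0\in N_{reg}$ and $B_r(x_0)\Subset B_1$,*
$$|u(x_0)|\le C(n)r^{-n}\int_{N\cap B_r(x_0)}(|u|+Kr^2).$$

*Proof.* For $t>M$, let $P(t)$ be the perimeter of $\{|u|>t\}$ in $N_{reg}$, and let $v(r)$ be its mass in $B_r$. The Michael–Simon inequality and the cutoffs give $v^{(n-1)/n}\le C(P(t)+v')$ for almost every $r$. If $v(s)^{(n-1)/n}>2CP(t)$, then $(v^{1/n})'\ge c$ on $(s,1)$, which contradicts $v\le\epsilon$. Hence $v(s)\le2CP(t)$, and the coarea formula proves (i).

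It follows that $u\in L^1_{loc}$. The function $w=(\epsilon^2+u^2)^{1/2}+K|x-x_0|^2/2n$ is subharmonic on $N_{reg}$. Admissibility gives $\int\nabla w\cdot\nabla\phi\le0$ for all ambient test functions $\phi\ge0$. Also $\int\operatorname{div}_N(wY)=0$ for test fields $Y$, as one sees by first truncating $w$. The usual proof of the mean value inequality uses only these two facts. Letting $\epsilon\to0$ proves (ii). ∎

Let $W^{1,2}(\Sigma)$ be the Sobolev space of $\Sigma_{reg}$. Truncation and the cutoffs show that $C_c^\infty(\Sigma_{reg})$ is dense in it. By the Michael–Simon inequality it embeds compactly in $L^2$. So there is an orthonormal basis of eigenfunctions $\phi_j$, with eigenvalues $\alpha_j(\alpha_j+n-2)$, where $0\le\alpha_j\to\infty$. Separation of variables shows that a locally bounded harmonic function on $\mathbf C\cap B_r$ satisfies
$$u=\sum c_jR^{\alpha_j}\phi_j,\qquad\int_{\mathbf C\cap B_r}|\nabla u|^2=\sum\alpha_jc_j^2r^{2\alpha_j+n-2}.\tag{2.3}$$
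The $\phi_j$ are bounded by Lemma 2.1. Thus $\mathfrak H$ is the finite-dimensional eigenspace with $\alpha_j=2$.

**Lemma 2.2.** *Let $L$ be a special Lagrangian in $\mathbb C^n$ with $t^{-1}L\to\mathbf C'$ as $t\to\infty$, where $\mathbf C'$ has multiplicity one and connected regular part. Let $u$ be admissible and harmonic on $L$, with $\int_{L\cap B_t}|\nabla u|$ of polynomial growth. Suppose that $|\nabla u|=O(t^{-5/4})$ on $L\cap tW$ for each compact $W$ disjoint from $\operatorname{Sing}\mathbf C'\cup\{0\}$. Then $u$ is constant.*

*Proof.* Fix $\epsilon>0$. Since $\mathbf C'_{reg}$ is connected, for large $t$ there is a value $c_t$ of $u$ in $B_t$ such that $|u-c_t|\le C_\epsilon t^{-1/4}$ on $L\cap B_{4t}$, outside a set of mass $\epsilon t^n$. Lemma 2.1 shows that $m(t)=\operatorname{osc}_{L\cap B_t}u$ has polynomial growth. Part (ii) then gives
$$m(t)\le C_\epsilon t^{-1/4}+C\epsilon\,m(2t).$$
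For small $\epsilon$, iteration yields $m(t)\le Ct^{-1/4}$. As $m$ is nondecreasing, it vanishes. ∎

### 2.3. Stratified cones and their deformations

Let $S=\operatorname{Sing}\mathbf C\cup\{0\}$ and $\rho=\operatorname{dist}(\cdot,S)$.

**Definition 2.3.** The multiplicity one cone $\mathbf C$ is *conically stratified* if the following hold for some $c,C>0$.

- **(S1)** For $x\in\mathbf C\setminus S$, the set $\mathbf C\cap B_{c\rho(x)}(x)$ is a single graph over $T_x\mathbf C$, with second derivatives at most $C/\rho(x)$.
- **(S2)** For $p\in S\cap\Sigma$ and $s\le t\le\frac12$, the set $S\cap B_t(p)$ is covered by $C(t/s)^{n-3}$ balls of radius $s$.
- **(S3)** If $p_i\in S\cap\Sigma$ and $r_i\to0$, then every subsequential limit $\mathbf C'$ of $r_i^{-1}(\mathbf C-p_i)$ is a translate of a multiplicity one cone with connected regular part.

By (S1) and Allard's theorem, the sets $r_i^{-1}(S-p_i)$ in (S3) converge to $S'=\operatorname{Sing}\mathbf C'$. So $S'$ satisfies (S2) at all scales.

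For $\alpha\in(0,1)$, let $\mathcal B$ be the Banach space of $1$-homogeneous maps $X:\mathbf C\to\mathbb C^n$ that are Lipschitz for the Euclidean distance and have $\rho(x)^\alpha[dX]_{C^\alpha(B_{c\rho(x)/2}(x))}$ bounded.

**Definition 2.4.** A *Kuranishi family* is a $C^1$ map $a\mapsto X_a\in\mathcal B$, for some $\alpha$, defined near $0\in\mathfrak H$, such that $X_0$ is the inclusion and the following hold.

- **(K1)** The cones $\mathbf C_a=X_a(\mathbf C)$ are Lagrangian. For $u\in\mathfrak H$, the normal part of $\frac d{dt}\big|_0X_{tu}$ is $J\nabla u$.
- **(K2)** The Lagrangian angle of $\mathbf C_a$ satisfies $\theta_a\circ X_a=R^{-2}w_a$ with $w_a\in\mathfrak H$.
- **(K3)** Either $a\mapsto X_a$ is real analytic, or $w_a\equiv0$. In the second case we call $\mathbf C$ *integrable*.

A rigid cone is integrable, by rotations. Given a Kuranishi family, write
$$S_a=X_a(S),\qquad\rho_a=\operatorname{dist}(\cdot,S_a),\qquad d_a=\operatorname{dist}(\cdot,\mathbf C_a).$$
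Then $|d_a-d_b|\le C|a-b|$ on $B_8$. The map $X_a-X_0$ has Lipschitz constant $O(|a|)$. Hence (S2) holds uniformly for $S_a$. Also, if $a_i\to0$, the blow-up limits of $(\mathbf C_{a_i},S_{a_i})$ are among the pairs $(\mathbf C',S')$ above.

Let $x\in\mathbf C_a\setminus S_a$ and $r=c\rho_a(x)$, with $c$ small. In $B_r(x)$ the cone $\mathbf C_a$ is a gradient graph whose potential $v$ solves $\operatorname{tr}\arctan D^2v=\theta_a$. The right side is $O(|w_a|)$ in the scale-invariant $C^{1,\alpha}$ norm. So $\mathbf C_a$ has uniform scale-invariant $C^{2,\alpha}$ bounds, and its mean curvature satisfies $|\vec H|\le C|w_a|/\rho_a$.

Suppose that in $B_r(x)$ a special Lagrangian $N$ is the graph of a normal field $J\xi$ over $\mathbf C_a$, with $e=r^{-1}|\xi|+|\nabla\xi|$ small. The difference of the two potentials solves a linear elliptic equation with right side $\theta_a$. Schauder estimates give, on $B_{r/2}(x)$,
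$$r^{-1}|\xi|+|\nabla\xi|+r^\alpha[\nabla\xi]_\alpha\le C\Big(r^{-n-2}\int_{N\cap B_r(x)}d_a^2\Big)^{1/2}+C|w_a|.\tag{2.4}$$
We also have
$$d\xi^\flat=O(e^2),\qquad\operatorname{div}\xi+\theta_a=O(e^2),\qquad|\xi-\nabla_{R\partial_R}\xi|\asymp|x^\perp|,\tag{2.5}$$
where $x^\perp$ is computed on $N$. The first two relations are the expansions of $\omega|_N=0$ and $\operatorname{Im}\Omega|_N=0$. The third holds because $x+J\nabla_{R\partial_R}\xi$ is tangent to $N$ at $x+J\xi$.

### 2.4. Examples

**Example 2.5.** Let $\mathbf K$ have dimension at least $3$ and a smooth connected link. Then $\mathbb R^k\times\mathbf K$ is conically stratified. If $\mathbf K$ is integrable in the sense of [CL], then by [CL, Lemma 2.5] the space $\mathfrak H$ is spanned by rotations and deformations of $\mathbf K$. These give a Kuranishi family with $w_a\equiv0$.

The cones $\mathbf C_l$ are instances of the twisted product construction [CLU, HK], applied to a singular factor.

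**Lemma 2.6.** *The cone $\mathbf C_l$ is special Lagrangian and conically stratified. It is rigid if $3\nmid l$.*

*Proof.* Let $\mathbf P=(\mathbf K_{HL})^l$, $n=m+1$ and $\zeta=e^{2\pi i/3}$. A direct computation shows that the parametrization pulls back $\lambda$ and $\operatorname{Im}\Omega$ to zero. For $z\ne0$, its only identifications are generated by $(z,t)\sim(\zeta z,t-2\pi/3)$. Thus the link is $(\Sigma_{\mathbf P}\times S^1)/\mathbb Z_3$, with metric $\frac mng_{\Sigma_{\mathbf P}}+m\,dt^2$, and its regular part is connected.

Near a point where exactly $j<l$ factors of $z$ vanish, an ambient diffeomorphism takes $\mathbf C_l$ to $\mathbb R^{n-3j}\times(\mathbf K_{HL})^j$. The blow-up limits of this product are products of planes and translates of $\mathbf K_{HL}$. Conditions (S1)–(S3) follow.

On $\mathbf K_{HL}$, stability implies that the eigenfunctions of $-\Delta+x\cdot\nabla$ in Gaussian $L^2$ with eigenvalue at most $2$ are polynomials. The same then holds on the product $\mathbf P$. So the homogeneous harmonic functions on $\mathbf P$ of degree at most $2$ are polynomials. In particular, the eigenvalues $\mu\le2m$ of $\Sigma_{\mathbf P}$ are $0$, $m-1$ and $2m$.

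The eigenfunctions on the link of $\mathbf C_l$ are spanned by the $u(z)e^{ijt}$, where $u$ has eigenvalue $\mu$ and $u(\zeta z)=\zeta^ju(z)$. The eigenvalue is $(n\mu+j^2)/m$. It equals $2n$ exactly when $j^2=n(2m-\mu)$. There are three cases.

- If $\mu=0$, then $j^2=6l(3l+1)$. This is impossible when $3\nmid l$.
- If $\mu=m-1$, then $j=\pm n\equiv\pm1\pmod3$. So $u$ is complex linear for $j=n$, and antilinear for $j=-n$.
- If $\mu=2m$, then $j=0$. So $u$ is a $\zeta$-invariant quadratic form, that is, a Hermitian form.

In the last two cases the eigenfunction is a combination of the functions $z_a\bar z_b$ on $\mathbb C^n$. It is traceless because it is harmonic. ∎

## 3. Non-concentration Estimates

In this section $\mathbf C$ is conically stratified and has a Kuranishi family. We consider special Lagrangians $N_i\to\mathbf C$ in $B_8$ and parameters $a_i\to0$. We abbreviate the subscript $a_i$ to $i$.

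The first lemma shows that multiplicity one persists for as long as the height stays small.

**Lemma 3.1.** *Let $p_i\in S_i$ with $\frac34\le|p_i|\le3$, and let $0<r_i\le\frac1{100}$. Suppose that*
$$\sup_{r_i\le t\le1/10}t^{-n-2}\int_{N_i\cap B_t(p_i)}(\rho_i/t)^{1/2}d_i^2\to0.$$
*Then $g_i(t)=\mathbf d\big(t^{-1}(N_i-p_i),t^{-1}(\mathbf C_i-p_i)\big)$ tends to $0$ uniformly on $[r_i,\frac1{100}]$.*

*Proof.* The $g_i$ are continuous, and they tend to $0$ uniformly for $t$ bounded away from zero. Suppose the claim fails. Then for any small $\epsilon>0$ there are, along a subsequence, $t_i\ge r_i$ with $t_i\to0$ and $g_i(t_i)=\epsilon$.

At scale $t_i$ the two currents subconverge to a special Lagrangian $L$ in $\mathbb C^n$ and to some $\mathbf C'$ as in (S3). By hypothesis $L$ is supported in $\mathbf C'$. The constancy theorem gives $L=q\mathbf C'$ for an integer $q$. So $\epsilon=|q-1|\,\mathbf d(\mathbf C',0)$. Since $0\in\mathbf C'$, we have $\mathbf d(\mathbf C',0)\ge c(n)$, which is a contradiction. ∎

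**Proposition 3.2.** *Suppose that $\sigma_i>0$ satisfy*
$$\|d_i\|_{L^2(N_i\cap\mathcal A^*)}+|w_i|\le\sigma_i,\qquad\delta(N_i)=o(\sigma_i).$$
*Then for every sequence $\tau_i\to0$,*
$$\int_{N_i\cap\mathcal A\cap\{\rho_i<\tau_i\}}d_i^2=o(\sigma_i^2).$$

*Proof.* Suppose instead that the integral is at least $c\sigma_i^2$ along a subsequence.

**Step 1: choice of a point and a scale.** Choose $M_i\to\infty$ with $M_i\delta(N_i)^2\le\sigma_i^2$. On $\mathcal A^*$ consider the measure
$$\nu_i=(d_i^2+M_i|x^\perp|^2)\|N_i\|+\sigma_i^2\|\mathbf C_i\|,$$
which has mass at most $C\sigma_i^2$. Let $U_i$ be the union of the balls $B_{\rho_i(y)/4}(y)$ over $y\in\mathcal A$ with $0<\rho_i(y)<\tau_i$. For $x\in U_i$ put
$$m_i(x)=\int_{N_i\cap B_{\rho_i(x)/2}(x)}d_i^2,\qquad G_i(x,y)=\frac{\rho_i(x)^{n-5/2}\rho_i(y)^{1/2}}{(\rho_i(x)+|x-y|)^{n-2}}.$$
Let $dx$ be Lebesgue measure on $\mathbb C^n$. We claim that
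$$\int_{U_i}m_i(x)\frac{dx}{\rho_i(x)^{2n}}\ge c\sigma_i^2,\qquad\int_{U_i}G_i(x,y)\frac{dx}{\rho_i(x)^{2n}}\le C\quad\text{for all }y\in\mathcal A^*.$$
The first bound follows from Fubini's theorem. For the second, take dyadic $s,t$ and consider the set where $\rho_i(x)\sim s$ and $\rho_i(x)+|x-y|\sim t$. It is empty unless $s\le Ct$ and $\rho_i(y)\le Ct$. By (S2) it has measure at most $C(t/s)^{n-3}s^{2n}$. It therefore contributes at most $C(s/t)^{1/2}(\rho_i(y)/t)^{1/2}$, and these terms have bounded sum.

Hence some $x_i\in U_i$ satisfies $\int G_i(x_i,y)\,d\nu_i(y)\le Cm_i(x_i)$. Let $r_i=\rho_i(x_i)\to0$, and let $p_i\in S_i$ be nearest to $x_i$. Write $m_i(x_i)=\epsilon_i^2r_i^{n+2}$. The $\epsilon_i$ are bounded, since $d_i\le\rho_i$. The form of $G_i$ gives
$$\int_{B_t(p_i)}(\rho_i/t)^{1/2}\,d\nu_i\le C(t/r_i)^{n-5/2}\epsilon_i^2r_i^{n+2}\qquad\text{for }r_i\le t\le\tfrac1{10}.\tag{3.1}$$
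Taking $t=r_i$ and using the last term of $\nu_i$, we find $|w_i|\le\sigma_i\le Cr_i\epsilon_i$. The first term of $\nu_i$ gives
$$t^{-n-2}\int_{N_i\cap B_t(p_i)}(\rho_i/t)^{1/2}d_i^2\le C\epsilon_i^2(r_i/t)^{9/2}.\tag{3.2}$$

Let $L_i=r_i^{-1}(N_i-p_i)$, and keep the names $\rho_i,d_i$ for the rescaled distance functions. Let $\ell_i$ be the linear function $\frac12\omega(p_i/r_i,\cdot)$. Then (3.1) gives, for $1\le t\le1/(10r_i)$,
$$\int_{L_i\cap B_t}(\rho_i/t)^{1/2}\Big(d_i^2+M_i\big|(\lambda+d\ell_i)|_{L_i}\big|^2\Big)\le C\epsilon_i^2t^{n-5/2}.\tag{3.3}$$
Pass to a subsequence so that $L_i\to L$, $r_i^{-1}(\mathbf C_i-p_i)\to\mathbf C'$ and $\epsilon_i\to\epsilon_\infty$. After a fixed translation, $\mathbf C'$ is a cone with vertex $0$. This changes only the linear functions $\ell_i$ and the constant in (3.3). Below, $W$ denotes any compact set disjoint from $S'$.

**Step 2: the case $\epsilon_\infty=0$.** By (3.2) and Lemma 3.1, $L=\mathbf C'$. So away from $S'$ the $L_i$ are graphs of normal fields $J\xi_i$ over the rescaled $\mathbf C_i$. By (2.4) and (3.3), $\xi_i/\epsilon_i$ subconverges in $C^1_{loc}(\mathbf C'_{reg})$ to a field $\xi$. It is nonzero by the definition of $\epsilon_i$. Since $|w_i|/\epsilon_i\to0$, (2.5) shows that $\xi$ is closed and coclosed. Writing $\rho'=\operatorname{dist}(\cdot,S')$, we have
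$$\int_{\mathbf C'\cap B_t}(\rho'/t)^{1/2}|\xi|^2\le Ct^{n-5/2}\qquad\text{for }t\ge1.$$

Interior estimates give $|\xi|=O(t^{-5/4})$ on $tW$. Dilating a loop to infinity shows that its period vanishes. Hence $\xi=\nabla u$ with $u$ harmonic. By (S2) and the Cauchy–Schwarz inequality,
$$\int_{\mathbf C'\cap B_t\cap\{s<\rho'<2s\}}|\xi|\le C(t)s^{5/4},$$
with $C(t)$ of polynomial growth. So $u$ is admissible, using cutoffs that depend on $\rho'/s$. Lemma 2.2 gives $\xi=0$, a contradiction.

**Step 3: the case $\epsilon_\infty>0$.** Now $L$ is not supported in $\mathbf C'$. By (3.2), Lemma 3.1 applies with $r_i$ replaced by $T_ir_i$, for any $T_i\to\infty$ with $T_ir_i\to0$. A diagonal argument gives $t^{-1}L\to\mathbf C'$ as $t\to\infty$.

Each component of $L_{reg}$ defines a special Lagrangian without boundary, since the singular set is $\mathcal H^{n-1}$-null. Its blow-down is nonzero and integral. As $\mathbf C'$ has multiplicity one, so does $L$. Thus $L_i\to L$ smoothly along $L_{reg}$.

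By (3.3), the closed forms $(\lambda+d\ell_i)|_{L_i}$ tend to zero in $L^2$ near any loop in $L_{reg}\setminus S'$. So $\lambda$ has zero period on such a loop. Every loop in $L_{reg}$ can be perturbed off $S'$, which has dimension at most $n-3$. Therefore $L$ is exact, with a harmonic primitive $\beta$.

By (3.3), and by (2.4) and (2.5) applied over $\mathbf C'$, we have $|\nabla\beta|=\frac12|x^\perp|=O(t^{-5/4})$ on $L\cap tW$. Lemma 2.2 shows that $\beta$ is constant. So $L$ is a cone and equals its blow-down $\mathbf C'$, a contradiction. ∎

## 4. Decay Estimates

### 4.1. Rigid cones with arbitrary singular set

This subsection does not use Section 3.

**Lemma 4.1.** *Let $\mathbf C$ be rigid. There are $\epsilon,\alpha>0$ such that every exact special Lagrangian $N$ in $B_8$ with $\mathbf d(N,\mathbf C)<\epsilon$ satisfies*
$$\delta(2N)\le2^{-\alpha}\max\{\delta(N),\delta(4N)\}.$$

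*Proof.* Let $\gamma=\min\{|\alpha_j-2|:\alpha_j\ne2\}$, and choose $\alpha>0$ with $2\cdot4^\alpha<4^\gamma+4^{-\gamma}$. Suppose the inequality fails for a sequence $N_i\to\mathbf C$, with primitives $\beta_i$.

The functions $u_i=(\beta_i-c_i)/\delta(N_i)$ have energy $\frac14$ in $B_8$. Since $\mathbf C_{reg}$ is connected, we can choose the constants $c_i$ so that $u_i$ subconverges smoothly on compact subsets of $\mathbf C_{reg}\cap B_8$ to a harmonic function $u$. Such subsets contain all but an arbitrarily small part of the mass in any smaller ball. Lemma 2.1 therefore bounds the $u_i$ uniformly on every smaller ball. The identity $\int\phi|\nabla u_i|^2=\frac12\int u_i^2\Delta\phi$ then shows that their energies converge there.

Put $I(r)=r^{-n-2}\int_{\mathbf C\cap B_r}|\nabla u|^2$. In the limit we obtain
$$I(4)>0,\qquad I(8)+I(2)\le2\cdot4^\alpha I(4).\tag{4.1}$$

Let $A\in\mathfrak{su}(n)$ and $\psi\in C_c^\infty(0,8)$. Choose $\varphi$ vanishing near $8$ with $\varphi'(R)=R\psi(R)$. We have $x\cdot Ax=0$, $D\mu_A=-JAx$ and $\nabla\beta_i=\frac12Jx^\perp$. So stationarity gives
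$$0=\int_{N_i}\operatorname{div}(\varphi Ax)=-\int_{N_i}\psi\,x^\perp\cdot Ax=2\int_{N_i}\psi\,\nabla\beta_i\cdot\nabla\mu_A.$$
As $\mu_A$ is harmonic, it follows that $\int_{N_i}u_i\nabla\psi\cdot\nabla\mu_A=0$. The integrands are uniformly bounded, so this identity passes to the limit. If $u_2$ is the degree $2$ part of $u$, the limit reads
$$\Big(\int_\Sigma u_2\,\mu_A\Big)\int\psi'(R)R^{n+2}\,dR=0.$$
By rigidity, $u_2=0$. Now (2.3) gives $I(8)+I(2)\ge(4^\gamma+4^{-\gamma})I(4)$, which contradicts (4.1). ∎

**Proposition 4.2.** *Let $\mathbf C$ be rigid. There are $\epsilon',C>0$ with the following property. If $N$ is exact and $\mathbf d(N,\mathbf C)+E(N)<\epsilon'$, then $N$ has a unique tangent cone $\mathbf C_0$ at $0$, and $\mathbf d(r^{-1}N,\mathbf C_0)\le Cr^\alpha$ for $r\le1$.*

*Proof.* By (2.1), $\delta_j\le\eta:=C\sqrt{\epsilon'}$ for all $j$. Suppose that $\mathbf d(N_j,\mathbf C)<\epsilon$ for $j\le k$. Repeated use of Lemma 4.1 gives
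$$\delta_j\le\eta\,2^{-\alpha\min(j,\,k+2-j)}\qquad\text{for }0\le j\le k+2.$$
By (2.2), $\mathbf d(N_{k+1},\mathbf C)\le\epsilon'+C\eta$, which is less than $\epsilon$ if $\epsilon'$ is small. So the hypothesis holds for all $k$. Letting $k\to\infty$ gives $\delta_j\le\eta2^{-\alpha j}$, and (2.2) completes the proof. ∎

*Proof of Theorem 1.5.* Apply Proposition 4.2 to a sufficiently large dilation of $N$ that is close to $\mathbf C$. ∎

### 4.2. The Łojasiewicz inequality

We return to the setting of Section 3, and first assign a parameter to each $N$ near $\mathbf C$.

Let $u_k$ be a basis of $\mathfrak H$. Choose a cutoff $\chi\ge0$, compactly supported in the interior of $\mathcal A\setminus S$, such that the matrix $\int_{\mathbf C}\chi\nabla u_k\cdot\nabla u_l$ is invertible. Choose ambient test functions $\psi_k$, supported in the same open set, with $\psi_k=0$ and $D\psi_k=\chi J\nabla u_k$ along $\mathbf C$. By (K1) and the inverse function theorem, the equations
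$$\int_N\psi_k=\int_{\mathbf C_a}\psi_k\qquad\text{for all }k\tag{4.2}$$
determine a small $a=a(N)$, which is Lipschitz with respect to $\mathbf d$. With this $a$, set
$$h(N)=\|d_a\|_{L^2(N\cap\mathcal A)}+|w_a|,\qquad h^*(N)=\|d_a\|_{L^2(N\cap\mathcal A^*)}+|w_a|.$$

**Proposition 4.3.** *For each $\epsilon>0$ there is $C$ such that every special Lagrangian $N$ sufficiently close to $\mathbf C$ satisfies*
$$h(N)\le C\delta(N)+\epsilon h^*(N).$$

*Proof.* Otherwise there are $N_i\to\mathbf C$ with $h(N_i)>i\delta(N_i)+\epsilon\sigma_i$, where $\sigma_i=h^*(N_i)$. Away from $S$, write $N_i$ as the graph of $J\xi_i$ over $\mathbf C_{a(N_i)}$. By (2.4), along a subsequence $\xi_i/\sigma_i\to\xi$ locally in $C^1$ in the interior of $\mathcal A^*\setminus S$, and $w_i/\sigma_i\to w\in\mathfrak H$. By Fatou's lemma, $\xi\in L^2$.

By (2.5), $\xi$ is closed and $1$-homogeneous, and $\operatorname{div}\xi=-R^{-2}w$. Therefore $\xi=\nabla u$ with $u=\frac12\xi\cdot x$. This function lies in $W^{1,2}(\Sigma)$ and solves
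$$(\Delta_\Sigma+2n)u=-w.$$
Testing against $w$ gives $w=0$, so $u\in\mathfrak H$. The limit of (4.2) is $\int\chi\nabla u_k\cdot\nabla u=0$ for all $k$. Hence $u=0$.

So $|w_i|=o(\sigma_i)$, and the integral of $d_i^2$ over $N_i\cap\mathcal A\cap\{\rho_i\ge\tau_i\}$ is $o(\sigma_i^2)$ for some $\tau_i\to0$. Proposition 3.2 handles the rest of $\mathcal A$. Thus $h(N_i)=o(\sigma_i)$, a contradiction. ∎

**Proposition 4.4.** *There are $C,\kappa>0$ such that every special Lagrangian $N$ sufficiently close to $\mathbf C$ satisfies*
$$\|N\|(B_1)-\|\mathbf C\|(B_1)\le Ch^*(N)^{1+2\kappa}.$$

*Proof.* Fix a smooth $\varphi(R)\ge0$ supported in $(1,2)$, with $\int n\varphi R^{n-1}dR=1$. Monotonicity gives $\|N\|(B_1)\le\int_N\varphi$. Put
$$F(a)=\int_{\mathbf C_a}\varphi=\|\mathbf C_a\|(B_1)=\frac1n\int_\Sigma|X_a|^{-n}\operatorname{Jac}X_a.$$
The field $D\varphi$ is tangent to $\mathbf C_a$, and the variation fields of the family are Lipschitz. The first variation formula and (S2) therefore give
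$$|dF(a)|\le C\int_{\mathbf C_a}\varphi|\vec H|\le C|w_a|.$$
If $w_a\equiv0$, then $F$ is constant. Otherwise $F$ is analytic by (K3), and the Łojasiewicz inequality applies. In both cases, for some $\kappa\in(0,\frac1{10}]$,
$$|F(a)-F(0)|\le C|w_a|^{1+2\kappa}.$$
It remains to show that $\int_N\varphi\le F(a)+C\sigma^{6/5}$ for $a=a(N)$ and every small $\sigma>h^*(N)$.

Set $s=\sigma^{2/5}$, and fix a small $\epsilon_1>0$. For $p\in S_a$ with $\frac34\le|p|\le3$, let $r(p)$ be the least $r\ge s$ such that
$$\int_{N\cap B_t(p)}d_a^2\le\epsilon_1t^{n+2}\qquad\text{for all }t\in[r,\tfrac1{10}].$$
Let $Z=\bigcup B_{r(p)}(p)$. By (S2), the balls with $r(p)=s$ cover mass at most $Cs^3$. Each of the other balls satisfies $r(p)^n\le Cs^{-2}\int_{N\cap B_{r(p)}(p)}d_a^2$. Vitali's lemma gives
$$\|N\|(Z)\le Cs^3+C\sigma^2s^{-2}\le C\sigma^{6/5}.$$

Let $x\in\mathcal A\setminus Z$ lie in the support of $N$. If $\epsilon_1$ is small and $N$ is close to $\mathbf C$, then $N$ is a single small normal graph over $\mathbf C_a$ in $B_{c\rho_a(x)}(x)$. When $\rho_a(x)\ge\frac1{100}$ this is Allard's theorem. Otherwise, first apply Lemma 3.1 at the nearest point $p\in S_a$ and at the scale $\rho_a(x)\ge r(p)$.

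Thus $N\cap\mathcal A\setminus Z$ is the graph of $J\xi$ over a subset $Y$ of $\mathbf C_a\cap\{\rho_a\ge s/2\}$. Put $e=\rho_a^{-1}|\xi|+|\nabla\xi|$. Summing (2.4) over a cover of bounded overlap gives $\int_Ye^2\le C\sigma^2s^{-2}$. The Jacobian of the graph is
$$1-\vec H\cdot J\xi+O(e^2)=1+O(|w_a|^2+e^2).$$
Also $\varphi(x+J\xi)=\varphi(x)+O(|\xi|^2)$, since $J\xi\perp x$. Hence $\int_{N\setminus Z}\varphi\le F(a)+C\sigma^{6/5}$, as required. ∎

*Proof of Theorem 1.3.* We may assume that every $E_j$ is positive, since otherwise $N$ is a cone near $0$. Write $h_j=h(N_j)$ and $h_j^*=h^*(N_j)$. By (2.2), $|a(N_{j+1})-a(N_j)|\le C\delta_j$. As $\mathcal A^*=\frac12\mathcal A\cup\mathcal A\cup2\mathcal A$, this gives
$$h_j^*\le C_0(h_{j-1}+h_j+h_{j+1}+\delta_{j-1}+\delta_j).\tag{4.3}$$
Fix a neighbourhood $\mathcal U$ of $\mathbf C$ on which Proposition 4.4 holds, and on which Proposition 4.3 holds with $\epsilon=1/(6C_0)$.

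Suppose that $N_j\in\mathcal U$ for $j_0\le j\le j_1$. All sums over $j$ below are over this range. Let $\Lambda=\sum\delta_j$ and $q=1/(1+2\kappa)$. Sum (4.3), apply Proposition 4.3, and bound the end terms by a constant. This gives $\sum h_j^*\le C(\Lambda+1)$. Proposition 4.4 says that $E_{j+3}^q\le Ch_j^*$, so
$$\sum E_j^q\le C(\Lambda+1).\tag{4.4}$$
On the other hand, (2.1) and the monotonicity of $E_j$ give
$$\sum\delta_j^2E_j^{-q}\le C\sum_{k\ge j_0}(E_k-E_{k+1})E_k^{-q}\le CE_{j_0}^{1-q}.$$
By the Cauchy–Schwarz inequality, $\Lambda^2\le CE_{j_0}^{1-q}(\Lambda+1)$. Hence
$$\Lambda\le CE_{j_0}^{(1-q)/2},\tag{4.5}$$
with $C$ independent of $j_0$ and $j_1$.

Choose $j_0$ large with $N_{j_0}$ very close to $\mathbf C$. By (2.2), (4.5) and induction on $j_1$, the sequence $N_j$ never leaves $\mathcal U$, and it is Cauchy. This proves uniqueness. Finally, (4.4) gives $E_j\le Cj^{-1/q}$. Then (4.5) gives $\sum_{k\ge j}\delta_k\le Cj^{-\kappa}$, which proves (1.1). ∎

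Corollary 1.4 follows from Theorem 1.3 and Lemma 2.6.

## 5. Existence of Kuranishi Families

Now let $\mathbf C$ have stable singularities. Let $p_0\ne0$ be a singular point, with tangent cone $\mathbf T\cong\mathbb R^k\times\mathbf K$. We use two results of Ye.

- The homogeneous harmonic functions on $\mathbf T$ of degree at most $2$ are the constants, the linear functions and the $\mu_A$ [Y, Lemma 2.4]. In particular $\mathbf T$ is rigid.
- If an exact multiplicity one special Lagrangian is weakly close to $\mathbf T$ in $B_2$, then in $B_1$ its singular set is a $k$-dimensional $C^{1,\alpha_0}$ submanifold. At each singular point $p$ its tangent cone is $\mathbf T_p=g_p\mathbf T$, where $p\mapsto g_p\in SU(n)$ is $C^{\alpha_0}$. The axis of $\mathbf T_p$ is the tangent space of the singular set [Y, Theorem 1.1].

Translates of cones are exact, so the second result applies to $\mathbf C$ near $p_0$. The density is constant along $S$ there. Hence Proposition 4.2 applies at one fixed scale to all $p\in S$ near $p_0$. After decreasing $\alpha_0$, we obtain the following, locally uniformly in $p\in S\setminus\{0\}$:
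$$r^{-1}(\mathbf C-p)\ \text{ is within }Cr^{\alpha_0}\text{ of }\mathbf T_p\text{ in }B_4.\tag{5.1}$$
This holds in the Hausdorff sense, and by Allard's theorem in $C^3$ on compact sets away from the axis. In particular $\mathbf C$ is conically stratified.

Let $\Gamma_p$ be the set of oriented tangent planes of $\mathbf T_p$. By (5.1) and the Hölder continuity of $g_p$, every tangent plane of $\mathbf C$ in $B_r(p)$ lies within $Cr^{\alpha_0}$ of $\Gamma_p$. Fix $\alpha<\alpha_0$ such that no $\mathbf T_p$ has a homogeneous harmonic function with degree in $(2,2+2\alpha)$. Hölder norms on $\mathbf C$ refer to the Euclidean distance.

### 5.1. Linear theory

**Lemma 5.1.** *Let $b(B,P)$ be a smooth function of a matrix $B$ and a plane $P$. Let $B(x)$ be a $C^\alpha$ matrix field such that $b(B(p),\cdot)$ is constant on $\Gamma_p$ for each $p\in S\setminus\{0\}$. Then $x\mapsto b(B(x),T_x\mathbf C)$, extended to $S$ by these constants, is locally $C^\alpha$ on $\mathbf C\setminus\{0\}$. Its norm is bounded in terms of $b$ and $\|B\|_{C^\alpha}$.*

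*Proof.* The constants $b_p$ depend on $p$ in a $C^\alpha$ way, since $B$ and $\Gamma_p$ do. Let $x\in\mathbf C$ be close to $S$, with nearest point $p\in S$. For $x'\in\mathbf C\cap B_{c\rho(x)}(x)$ write
$$b(B(x'),T_{x'}\mathbf C)-b_p=\big[b(B(x'),T_{x'}\mathbf C)-b(B(p),T_{x'}\mathbf C)\big]+\big[b(B(p),T_{x'}\mathbf C)-b_p\big].$$
On this ball each bracket is $O(\rho(x)^\alpha)$ and has bounded $C^\alpha$ seminorm. For the first bracket use (S1), and for the second use (5.1). Points that are further apart are compared through their nearest points in $S$. ∎

Let $\mathcal F$ be the Banach space of $2$-homogeneous functions $f$ on $\mathbf C$ with $f|_\Sigma\in W^{1,2}(\Sigma)$ and $\Delta_{\mathbf C}f|_\Sigma\in C^\alpha(\Sigma)$. By Section 2.2, the map $\Delta_{\mathbf C}:\mathcal F\to C^\alpha(\Sigma)$ has kernel $\mathfrak H$, and its range is the $L^2$-orthogonal complement of $\mathfrak H$.

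**Proposition 5.2.** *There is a bounded linear map $f\mapsto H_f$ from $\mathcal F$ to the $2$-homogeneous $C^{2,\alpha}$ functions on $\mathbb C^n\setminus\{0\}$, with $H_f|_{\mathbf C}=f$.*

*Proof.* It suffices to construct local extensions near points of $\Sigma$. These are patched by a partition of unity, and the result $H$ is replaced by $R^2H(x/R)$. At regular points the construction is standard, so we work near $p_0\in S\cap\Sigma$. Let $\|f\|_{\mathcal F}\le1$ and $y=\Delta f$. By Lemma 2.1, $f$ is bounded near $\Sigma$.

**Step 1: spaces of polynomials.** The linear span of $\mathbf T_p$ is $(JT_pS)^\perp$. Let $\mathcal P$ be the space of polynomials of degree at most $2$ that are invariant under translation along $JT_{p_0}S$. For $p\in S$ near $p_0$, let $\mathcal K_p$ be the space of quadratic forms in $\mathcal P$ that vanish on $\mathbf T_p$. It depends on $p$ in a $C^{\alpha_0}$ way. Set
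$$\mathcal P_p=\{q\in\mathcal P:\ D^2q\perp\mathcal K_p\}.$$
Every polynomial of degree at most $2$ agrees on $p+\mathbf T_p$ with exactly one element of $\mathcal P_p$. By (5.1), for small $r$,
$$\sup_{B_r(p)}|q|\le C\sup_{\mathbf C\cap B_r(p)}|q|\qquad\text{for }q\in\mathcal P_p.\tag{5.2}$$
Recall that $\Delta_{\mathbf C}q=\operatorname{tr}_{T_x\mathbf C}D^2q$. So if $q$ has constant Laplacian $c$ on $p+\mathbf T_p$, then
$$|\Delta_{\mathbf C}q-c|\le C|D^2q|r^{\alpha_0}\quad\text{on }\mathbf C\cap B_r(p).\tag{5.3}$$

**Step 2: expansion at singular points.** We use Caffarelli's iteration [C]. There are $\tau,\epsilon,r_0>0$ with the following property. Let $r\le r_0$, and let $v$ have finite energy, with $|v|\le1$ and $r^2|\Delta v|\le\epsilon$ on $\mathbf C\cap B_r(p)$. Then there is $q\in\mathcal P_p$, harmonic on $p+\mathbf T_p$, with
$$\sup_{B_r(p)}|q|\le C,\qquad\sup_{\mathbf C\cap B_{\tau r}(p)}|v-q|\le\tau^{2+\alpha}.$$

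To see this, let $r,\epsilon\to0$ and rescale. The functions $v$ subconverge in $L^2$ to a bounded harmonic function on some $\mathbf T_p\cap B_1$. Its part of degree at most $2$ in (2.3) is a polynomial $q$. The remainder has $L^2$ average at most $C\tau^{2+2\alpha}$ on $B_{2\tau}$. By (5.3), $\Delta(v-q)\to0$ uniformly. So Lemma 2.1(ii) turns the $L^2$ bound into the required supremum bound, if $\tau$ is small.

Let $q^0\in\mathcal P_p$ agree with $y(p)|x-p|^2/2n$ on $p+\mathbf T_p$, and let $r_j=\tau^jr_0$. We construct $q^j\in\mathcal P_p$, with Laplacian $y(p)$ on $p+\mathbf T_p$, such that
$$\sup_{\mathbf C\cap B_{r_j}(p)}|f-q^j|\le Mr_j^{2+\alpha},\qquad\sup_{B_{r_j}(p)}|q^{j+1}-q^j|\le CMr_j^{2+\alpha}.$$
At each stage the earlier bounds give $|D^2q^j|\le CM$. By (5.3),
$$|\Delta(f-q^j)|\le Cr_j^\alpha+CMr_j^{\alpha_0}\le\epsilon Mr_j^\alpha\quad\text{on }\mathbf C\cap B_{r_j}(p),$$
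provided that $r_0$ is chosen small and then $M$ large. So the induction continues. The limit $q_p\in\mathcal P_p$ is bounded, has Laplacian $y(p)$ on $p+\mathbf T_p$, and satisfies
$$|f-q_p|\le C|x-p|^{2+\alpha}\quad\text{on }\mathbf C\text{ near }p.\tag{5.4}$$
By (5.2), $q_p$ is determined by (5.4), so it is linear in $f$.

**Step 3: extension.** Let $p,p'\in S$ and $r=|p-p'|$. Let $Q\in\mathcal K_p$ be the projection of the quadratic part of $q_p-q_{p'}$. Since $D^2q_{p'}\perp\mathcal K_{p'}$, we have $|Q|\le Cr^{\alpha_0}$. Apply (5.2) to $q_p-q_{p'}-Q(\cdot-p)$ and use (5.4). This gives
$$\sup_{B_r(p)}|q_p-q_{p'}|\le Cr^{2+\alpha}.$$
This is Whitney's compatibility condition. His linear extension operator [St, Chapter VI] gives an ambient function $H_0\in C^{2,\alpha}$ with $2$-jet $q_p$ at each $p\in S$ near $p_0$.

On $\mathbf C$ we have $f-H_0=O(\rho^{2+\alpha})$. By Lemma 5.1, $\Delta(f-H_0)$ is $C^\alpha$ and vanishes on $S$. Interior Schauder estimates show that $f-H_0$ is $O(\rho^{2+\alpha})$ in the scale-invariant $C^{2,\alpha}$ norm on balls of radius $c\rho$. Extend it off $\mathbf C$ by nearest point projection, cutting off smoothly at distance comparable to $c\rho$. The result is $C^{2,\alpha}$, with zero $2$-jet on $S$. Adding it to $H_0$ gives the local extension. ∎

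In particular $\mathfrak H\subset C^\alpha(\Sigma)$.

### 5.2. The nonlinear problem

For a symplectic matrix $B$ near $I$ and an oriented Lagrangian plane $P$, put
$$\Theta(B,P)=\arg\Omega(BP)-\arg\Omega(P).$$
This is analytic in $B$. For symmetric $Q$, its derivative at $I$ in the direction $JQ$ is $\operatorname{tr}_PQ$.

Let $\mathcal X$ be the Banach space of $2$-homogeneous $C^{2,\alpha}$ functions $H$ on $\mathbb C^n\setminus\{0\}$ such that $P\mapsto\operatorname{tr}_PD^2H(p)$ is constant on $\Gamma_p$ for each $p\in S\cap\Sigma$. Every $H_f$ lies in $\mathcal X$, because $\operatorname{tr}_{T_x\mathbf C}D^2H_f=\Delta f$ is continuous at $p$.

**Proposition 5.3.** *There is an analytic map $H\mapsto X_H=\mathrm{id}+JDH+O(\|H\|^2)$ from a neighbourhood of $0\in\mathcal X$ to the $1$-homogeneous $C^{1,\alpha}$ maps of $\mathbb C^n\setminus\{0\}$, with the following properties. Each $X_H$ is symplectic, and $\Theta(DX_H(p),\cdot)$ is constant on $\Gamma_p$ for each $p\in S\cap\Sigma$.*

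*Proof.* **Step 1: the symplectic condition.** We argue as Ebin–Marsden do [EM]. The map $X\mapsto X^*\omega-\omega$ is polynomial. It takes values in the closed $2$-forms with $0$-homogeneous $C^\alpha$ coefficients, and its derivative at the identity is $V\mapsto d\iota_V\omega$.

Any such form equals $d(R^2\eta)$, for a $1$-form $\eta$ on $S^{2n-1}$ with $\eta,d\eta\in C^\alpha$. Hodge theory gives $\eta=dv+\eta'$ with $v,\eta'\in C^{1,\alpha}$. Then
$$d(R^2\eta)=d(R^2\eta'-2vR\,dR),$$
so the derivative has a bounded right inverse. Hence the symplectic maps near the identity form an analytic Banach submanifold $\mathcal G$. Its tangent space consists of the fields $JDH$, with $H$ a $2$-homogeneous $C^{2,\alpha}$ function.

**Step 2: the condition at one point.** We regard functions on $\Gamma_p$ as functions on the link of the cross-section of $\mathbf T_p$. Let $\mathcal E_p$ be the finite-dimensional space of mean-zero parts of the functions $P\mapsto\operatorname{tr}_PQ$. Let $\Psi_p(B)$ be the $L^2$ projection of $\Theta(B,\cdot)$ to $\mathcal E_p$. Then $\Psi_p$ is a submersion at $I$. So $Z_p=\Psi_p^{-1}(0)$ is a submanifold near $I$, and its tangent space consists of the $JQ$ with $\operatorname{tr}_PQ$ constant on $\Gamma_p$.

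We claim that $\Theta(B,\cdot)$ is constant on $\Gamma_p$ for all $B\in Z_p$ near $I$. Let $JQ\in T_IZ_p$. Then $Q(x,x)-cR^2$ is harmonic on $\mathbf T_p$ for some $c$. By rigidity, $JQ=A+JQ_0$, where $A\in\mathfrak u(n)$ and $Q_0(x,x)$ vanishes on $\mathbf T_p$.

For any such $Q_0$, the field $JQ_0x$ is tangent to the regular part of $\mathbf T_p$. So for $P\in\Gamma_p$ the plane $e^{tJQ_0}P$ is special Lagrangian for small $t$, and by analyticity for all $t$. It follows that $\Theta(e^Ae^{JQ_0},\cdot)$ is constant on $\Gamma_p$. Thus $(A,Q_0)\mapsto e^Ae^{JQ_0}$ maps into $Z_p$ and is a submersion at $0$. This proves the claim. The neighbourhood of $I$ is uniform in $p$, since locally the $\mathbf T_p$ are unitarily equivalent.

**Step 3: the condition along $S$.** The spaces $\mathcal E_p$ form a $C^{\alpha_0}$ vector bundle $\mathcal E$ over $S\cap\Sigma$. The map
$$\Psi:\mathcal G\to C^\alpha(S\cap\Sigma;\mathcal E),\qquad\Psi(X)(p)=\Psi_p(DX(p)),$$
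is analytic. Its derivative at the identity has kernel $\mathcal X$. We construct a bounded right inverse.

Every $P\in\Gamma_p$ contains $T_pS$. So a section of $\mathcal E$ can be represented, linearly, by a $C^\alpha$ family of symmetric matrices $Q_p$ that annihilate $T_pS$. Extend $Q_p$ to be constant along rays. Since $S$ is $C^{1,\alpha_0}$, we have $|Q_p(p'-p)|\le C|p'-p|^{1+\alpha_0}$ for $p'\in S$. So the jets $\frac12Q_p(x-p,x-p)$ satisfy Whitney's condition. Let $H$ be their extension. As $Q_pp=0$, the function $R^2H(x/R)$ has the same jets on $S\cap\Sigma$. This is the required right inverse.

By the implicit function theorem, $\Psi^{-1}(0)$ is an analytic submanifold with tangent space $\mathcal X$. We take $H\mapsto X_H$ to be a chart for it. ∎

**Proposition 5.4.** *A multiplicity one cone with stable singularities has an analytic Kuranishi family.*

*Proof.* For small $f\in\mathcal F$, the cone $X_{H_f}(\mathbf C)$ is Lagrangian. Its angle, pulled back to $\Sigma$, is
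$$\theta(f)(x)=\Theta(DX_{H_f}(x),T_x\mathbf C).$$
By Proposition 5.3 and Lemma 5.1, $\theta(f)\in C^\alpha(\Sigma)$.

We claim that $\theta$ is analytic as a map into $C^\alpha(\Sigma)$. Extend $\Theta(\cdot,P)$ and $f\mapsto X_{H_f}$ holomorphically to small complex balls. The constancy on each $\Gamma_p$ persists by analytic continuation. So Lemma 5.1 bounds $\theta(f)$ in $C^\alpha(\Sigma;\mathbb C)$ on a complex ball. A bounded map into this space whose point evaluations are holomorphic is holomorphic, by Cauchy's formula. This proves the claim.

The derivative of $\theta$ at $0$ is $\Delta_{\mathbf C}$. Let $\Pi$ be the $L^2(\Sigma)$ projection onto $\mathfrak H$. The map
$$f\mapsto\big(\Pi f,\ (1-\Pi)\theta(f)\big)\in\mathfrak H\oplus(1-\Pi)C^\alpha(\Sigma)$$
has invertible derivative at $0$. Let $f(a)=a+O(|a|^2)$ be the preimage of $(a,0)$, and put $X_a=X_{H_{f(a)}}|_{\mathbf C}$. This is an analytic map into $\mathcal B$. The normal part of $JDH_u$ is $J\nabla u$, which gives (K1). Since $\theta(f(a))\in\mathfrak H$, (K2) holds. ∎

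*Proof of Theorem 1.1 and Corollary 1.2.* The cone $\mathbf C$ is conically stratified by (5.1), and it has a Kuranishi family by Proposition 5.4. So Theorem 1.3 applies. For the corollary, the tangent cones of $\mathbf K_1\times\mathbf K_2$ at its nonzero singular points are cylinders over $\mathbf K_1$ or $\mathbf K_2$. ∎
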